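\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[authoryear,round]{natbib}

\newenvironment{proof}{{\noindent\bf Proof.}}{\hfill $\Box$ \medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\large\bf Uniqueness of obliquely reflecting diffusions\\ in arbitrary Jordan domains}
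\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study stochastic differential equations with oblique reflection in a planar domain whose boundary is, locally, a Jordan arc. The dispersion matrix is Lipschitz and nonsingular, the drift is locally bounded and measurable, and the direction of reflection is an arbitrary Borel vector field. We assume no smoothness of the boundary and no condition relating the directions of reflection to the geometry. Solutions may fail to be semimartingales at a closed set of harmonic measure zero.

We prove uniqueness in distribution for every starting point outside a countable subset of the boundary, which is given by an integral test. This set is empty for uniformly oblique reflection in a piecewise $C^1$ domain, whatever its corners and cusps. An example shows that it cannot be ignored in general. We also give a necessary and sufficient condition for the existence of a stationary reflecting Brownian motion with integrable reflection term.

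The proof computes the Green function of an arbitrary solution by solving a Riemann--Hilbert problem for Pick functions.
\end{abstract}

\section{Introduction}

This paper proves uniqueness in distribution for diffusions with oblique reflection in the plane, that is, for solutions of
\[X(t)=X(0)+\int_0^tb(X(s))ds+\int_0^t\sigma(X(s))dW(s)+\int_0^t\gamma(X(s))d\Lambda(s),\]
where $X$ stays in $\overline D$ and $\Lambda$ increases only when $X$ is on $\partial D$. All we ask of $D$ is that, near each boundary point, it lie on one side of a Jordan arc. It may have any number of corners and cusps, and its boundary may be nonrectifiable or have positive area.

The direction of reflection $\gamma$ is any Borel field of unit vectors. On a set of harmonic measure zero the direction need not be specified at all, and at a closed subset of that set the reflection term may have infinite variation. The matrix $\sigma$ is locally Lipschitz and nonsingular, and $b$ is locally bounded and measurable. Section \ref{assumptions} contains the precise definitions.

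For Brownian motion with a constant angle of reflection on each side, existence and uniqueness were studied by \cite{VW85} in a wedge, by \cite{DT93} in a cusp and by \cite{DW95} in convex polyhedra. For variable coefficients and curved boundaries, \cite{DI93} prove strong uniqueness under a condition that excludes cusps and many corners. \cite{CK18} prove weak uniqueness from the tip of a cusp by scaling and coupling. The most general planar result we know of is \cite{CK24}. There the domain is piecewise $C^1$, with some additional regularity at the corners and cusps, and $\gamma$ is Lipschitz and uniformly oblique on each side. Moreover, at each corner, some vector of the normal cone must have positive scalar product with all directions of reflection. The matrix $\sigma$ may degenerate away from the corners.

A second line of work treats Brownian motion with irregular angles of reflection. \cite{Tsu80} and \cite{BM93} consider the half plane, while \cite{Rog91} and \cite{DeB96} use Pick functions in a wedge. \cite{BCMR17} construct obliquely reflected Brownian motions in all bounded, simply connected domains, as conformal images of processes in the disc and as limits of processes in smooth domains. That construction does not say whether the process solves a stochastic equation in the rough domain, or whether such an equation has other solutions.

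Here we show that, in two dimensions, uniqueness needs none of the regularity or geometric assumptions above. We first reduce the problem to Brownian motion, and define by an integral test a countable set of boundary points, which we call {\em branch points} (Section \ref{reduction}). Informally, on both sides of a branch point $\gamma$ becomes tangential and points away from it.

Our main result, Theorem \ref{main}, states that {\em any two solutions that start at the same point, other than a branch point, have the same distribution}. At a branch point there is at most a one-parameter family of solutions, and uniqueness can indeed fail (Section \ref{example}). For nonsingular $\sigma$ the theorem contains the weak uniqueness results of \cite{CK18,CK24}. It also covers cusps at which the two limiting directions of reflection are opposite, corners at which the process is not a semimartingale, and Lipschitz or fractal domains with discontinuous $\gamma$.

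The proof does not examine the singular points one at a time. We show that the occupation density of any solution, suitably stopped, is the imaginary part of a holomorphic function that satisfies a boundary condition almost everywhere (Section \ref{boundary}). Since the density is nonnegative, this is enough to compute it (Section \ref{green}). The beginning of Section \ref{uniqueness} describes the argument in more detail.

Geometric conditions are needed only for existence. In Section \ref{existence} we show that, in a Jordan domain, a stationary solution with integrable reflection term exists essentially when a certain holomorphic function belongs to the Hardy space $H^1$. As a consequence, the condition of \cite{VW85} gives existence from interior points in curved domains with variable coefficients. We do not study existence from boundary points; for corners and cusps see \cite{CK18,CK24}. Auxiliary lemmas are proved in Section \ref{technic}.

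Several ingredients come from earlier work. The relation between the stationary density, its harmonic conjugate and the angle of reflection goes back to \cite{HLS85} for smooth data and is the basis of \cite{BCMR17}. Our approximation by smooth domains in Section \ref{existence} follows the latter paper. Identity (\ref{BAR}) is a form of the basic adjoint relation of \cite{HW87}. The measure $\rho$ in (\ref{rho}) is obtained from the angle of reflection by the Markov--Krein correspondence (see \cite{Ker98}), and the test for its atoms is due to \cite{AD56}. Quotients of Cauchy transforms like the one in (\ref{kernel}) were studied by \cite{Pol93}. The example in Section \ref{example} is in the spirit of those of \cite{TTW74} for stable processes with drift.

One reason to want such a theorem is that invariance principles for reflecting processes, such as that of \cite{KW07}, take uniqueness of the limit as a hypothesis. Theorem \ref{main} verifies it for nondegenerate planar limits under very weak conditions. The method is specific to dimension two.

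Section \ref{notation} lists our notation.

\section{Formulation of the problem and assumptions}\label{assumptions}

We identify $\R^2$ with $\C$. The assumption on the domain is purely topological.

\begin{condition}\label{domcond}
$D\subset\R^2$ is open. Every $p\in\partial D$ has an open neighborhood $O$ and a homeomorphism of $O$ onto the unit disc that maps $p$ to $0$ and $O\cap D$ onto the open upper half of the disc.
\end{condition}

By the Schoenflies theorem, this holds for every domain bounded by finitely many disjoint Jordan curves. It also holds for wedges, unbounded cusps and regions above the graph of a continuous function.

\begin{condition}\label{eqcond}
On a neighborhood of $\overline D$, the $2\times2$ matrix $\sigma$ is locally Lipschitz and nonsingular, and $b$ is Borel measurable and locally bounded.
\end{condition}

A Borel set $N\subseteq\partial D$ is {\em negligible} if the diffusion with coefficients $b$ and $\sigma$, started at any point of $D$, has probability zero of first leaving $D$ at a point of $N$. For example, countable sets are negligible.

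\begin{condition}\label{dircond}
$\gamma:\partial D\rightarrow\R^2$ is Borel measurable and $|\gamma|=1$. The set $N\subseteq\partial D$ is negligible, and $V\subseteq N$ is closed. Both may be empty.
\end{condition}

These three conditions are in force throughout.

\begin{definition}\label{solution}
Let $X$ be a continuous, adapted process with values in $\overline D$, on a filtered probability space that carries a standard Brownian motion $W$. Define $K$ by
\begin{equation}\label{SDER}
X(t)=X(0)+\int_0^tb(X(s))ds+\int_0^t\sigma(X(s))dW(s)+K(t),\qquad t\geq0.
\end{equation}
We call $X$ a {\em solution} if, almost surely:
\begin{itemize}
\item[a)] $\int_0^\infty\one_V(X(s))ds=0$;
\item[b)] $K$ has locally finite variation on $\{t\geq0:X(t)\notin V\}$, and its variation measure $\Lambda$ on this set is carried by $\{t:X(t)\in\partial D\}$;
\item[c)] $dK(t)=\gamma(X(t))d\Lambda(t)$ on $\{t:X(t)\notin N\}$.
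\end{itemize}
\end{definition}

\begin{remark}
If $V=\emptyset$, this is the usual stochastic differential equation with reflection, except that all directions are allowed on $N$. Thus, taking for $N$ the set of corners and tips, the solutions of \cite{CK18,CK24} are solutions in our sense. The set $V$ accommodates processes that are not semimartingales, as in \cite{VW85} and \cite{KR17}. No integrability of $\Lambda$ and no Markov property are assumed.
\end{remark}

\begin{remark}
Some topological condition is necessary. If $D$ is the complement of a line and $\gamma$ is a fixed normal to the line, then skew Brownian motions with different parameters solve the same equation.
\end{remark}

We will use two standard facts. First, It\^o's formula, with boundary term $\int\langle\nabla u(X),dK\rangle$, holds for every $u\in C^2(\R^2)$ that is locally constant in a neighborhood of $V$. To see this, split time at the successive entrances into a small neighborhood of $V$ and exits from a slightly larger one. Second, if $S$ is a finite stopping time, then almost every conditional distribution of $X(S+\cdot)$, given the past at time $S$, is the distribution of a solution starting at $X(S)$.

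The problem is local. A {\em cell} is a subset $Q$ of $D$ that corresponds, under one of the homeomorphisms in Condition \ref{domcond}, to an open half disc centered at $0$ of radius less than $1$. A cell is a Jordan domain. Its boundary consists of an open arc $I\subset\partial D$ and a closed arc $\Sigma$ that lies in $D$ except for its endpoints. Set
\[\tau:=\inf\{t\geq0:X(t)\in\Sigma\},\]
which may be infinite. A {\em stopped solution} is a process in $\overline Q$ that satisfies Definition \ref{solution} up to time $\tau$ and is constant afterwards.

\section{Reduction to Brownian motion and branch points}\label{reduction}

The coefficients can be removed by isothermal coordinates, a time change and a change of measure. This alters $D$ and $\gamma$, which does no harm because we assume no regularity of either.

\begin{lemma}\label{isothermal}
Let $Q$ be a cell, or let $Q=D$ be a Jordan domain and $\tau=\infty$. There is an orientation preserving $C^1$ diffeomorphism $\Xi$ of $\R^2$ with the following properties.
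\begin{itemize}
\item[(i)] $D\Xi\,\sigma\sigma^TD\Xi^T$ is a multiple of the identity at each point near $\overline Q$.
\item[(ii)] The distributions of stopped solutions starting at $x$ correspond one to one to the distributions of stopped solutions starting at $\Xi(x)$ for the data
\[\Xi(D),\quad\sigma=\mathrm{Id},\quad b=0,\quad\frac{D\Xi\,\gamma}{|D\Xi\,\gamma|}\circ\Xi^{-1},\quad\Xi(N),\quad\Xi(V).\]
The correspondence preserves convex combinations.
\item[(iii)] $\Xi(N\cap\partial Q)$ has harmonic measure zero in $\Xi(Q)$.
\end{itemize}
\end{lemma}

\begin{proof}
Modify $a:=\sigma\sigma^T$ away from $\overline Q$ so that it is Lipschitz, uniformly positive definite and equal to the identity outside a compact set. The Beltrami equation for the metric $a^{-1}$ then has a solution $\Xi$ that is a $C^1$ diffeomorphism of the plane (\cite{AIM09}, Chapters 5 and 15). Thus $D\Xi\,a\,D\Xi^T=r^2\,\mathrm{Id}$, with $r$ continuous and positive.

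Set $A:=a/\sqrt{\det a}$. The vectors $A\nabla\Xi_j$ are the columns of the adjugate of $D\Xi$, so $\mathrm{div}(A\nabla\Xi_j)=0$. Since $A$ is Lipschitz, $\Xi\in W^{2,q}_{loc}$ for all $q<\infty$, and $\mathrm{tr}(aD^2\Xi_j)$ is locally bounded. By the chain rule, $\Xi^{-1}$ belongs to the same spaces and has a locally bounded Laplacian.

Denote mollification by a superscript $\epsilon$. By H\"older's inequality,
\[\mathrm{tr}(aD^2\Xi_j^\epsilon)-\big(\mathrm{tr}(aD^2\Xi_j)\big)^\epsilon=O(\epsilon^{1-2/q})\]
locally uniformly. Hence $\mathrm{tr}(aD^2\Xi^\epsilon_j)\rightarrow\mathrm{tr}(aD^2\Xi_j)$ boundedly and almost everywhere on $\overline Q$, while $\Xi^\epsilon\rightarrow\Xi$ in $C^1$. A solution spends zero time in each Lebesgue null set: in $D$ by Krylov's estimate (\cite{Kry80}, Chapter 2), and on $\partial D$ by Lemma \ref{zerotime}. We can therefore pass to the limit in It\^o's formula. The process $Z:=\Xi(X)$ satisfies
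\[dZ=\tilde b(Z)dt+r(X)d\tilde W+d\tilde K,\]
where $\tilde b$ is bounded and Borel, $\tilde W$ is a Brownian motion, and $d\tilde K=D\Xi(X)dK$ on $\{t:X(t)\notin V\}$.

Changing time by $\int r^2(X)dt$ removes $r$. Girsanov's theorem, applied on path space for each finite horizon, then removes the drift. Since $Z$ spends no time on the boundary, the driving Brownian motion up to the exit time can be recovered from $\int\one_{\Xi(D)}(Z)dZ$. So the Girsanov density is a functional of $Z$. Each step acts linearly on distributions and can be reversed in the same way, which gives (ii). The same transformations, applied up to the exit time from $Q$, give (iii).
\end{proof}

Let $Q$ be a cell, and suppose that this reduction has been made. Let $\psi$ map the upper half plane $\HH$ conformally onto $Q$, and let $\varphi:=\psi^{-1}$. By Carath\'eodory's theorem, $\psi$ extends to a homeomorphism of $\overline\HH\cup\{\infty\}$ onto $\overline Q$. We choose it so that $\psi((-1,1))=I$.

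For $t\in(-1,1)$, set
\begin{equation}\label{beta}
\beta(t):=\arg\frac{\gamma(\psi(t))}{\psi'(t)}\in[0,\pi],
\end{equation}
provided that $\psi'$ has a finite, nonzero nontangential limit $\psi'(t)$ and that the quotient lies in $\overline\HH$. At all other $t\in(-1,1)$ set $\beta(t):=\pi/2$. Where the boundary is smooth and $\gamma$ points inward, $\beta$ is the angle from the tangent to $\gamma$.

\begin{definition}\label{branch}
The point $\psi(t_0)\in I$ is a {\em branch point} if
\begin{equation}\label{test}
\int_0^\delta\big[\beta(t_0+s)+\pi-\beta(t_0-s)\big]\frac{ds}s<\infty\qquad\mbox{for small }\delta>0.
\end{equation}
For general coefficients, $x$ is a branch point if $\Xi(x)$ is one.
\end{definition}

The definition does not depend on $Q$, $\Xi$ or $\psi$. Indeed, two choices of $\Xi$ differ by a conformal map near the point. By Schwarz reflection, the two half plane coordinates then differ by a map that is analytic across $\R$, with positive derivative there. Such a map preserves $\beta$ and (\ref{test}).

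\begin{remark}\label{nobranch}
Suppose that, on at least one side of $x$, the boundary with $x$ removed is a $C^1$ arc on which $\langle\gamma,\nu\rangle\geq c>0$, where $\nu$ is the inward normal. By Lindel\"of's theorem (\cite{Pom92}, Section 3.2), $\arg\psi'$ is the direction of the tangent there. So $\beta$ is bounded away from $0$ and $\pi$ on that side, and $x$ is not a branch point.
\end{remark}

Extend $\beta$ by $\pi$ on $(-\infty,-1]$ and by $0$ on $[1,\infty)$. The function
\[k(\zeta):=(\zeta+1)\exp\Big(\frac1\pi\int_{-1}^1\frac{\beta(t)}{t-\zeta}dt\Big)\]
is a Pick function, that is, it is holomorphic in $\HH$ with $\Im k\geq0$. Its argument has boundary values $\beta$. The Pick function $m:=-1/k$ is holomorphic off $[-1,1]$, real on $\R\setminus[-1,1]$ and asymptotic to $-1/\zeta$. Hence there is a probability measure $\rho$ on $[-1,1]$ such that
\begin{equation}\label{rho}
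m=\St[\rho],\qquad\mbox{where}\quad\St[\mu](\zeta):=\int\frac{\mu(dt)}{t-\zeta}.
\end{equation}
Since $\rho(\{t_0\})=\lim_{y\downarrow0}y/|k(t_0+iy)|$, Lemma \ref{atoms} shows that (\ref{test}) holds exactly at the atoms of $\rho$. In particular, {\em the set of branch points is countable}.

\section{Uniqueness in distribution}\label{uniqueness}

Consider Brownian motion reflecting in a cell, and observe it between two stopping times at which it lies on $\partial Q$. Its expected occupation density $G$ is then a nonnegative harmonic function. If the data are smooth, an integration by parts shows that $G/2$ is the imaginary part of a holomorphic function $g$ such that $g-F$ has argument $\beta$ on the boundary. Here $F$ is the difference between the distribution functions of the final and the initial position.

We will prove that this relation holds almost everywhere, without any smoothness. The main difficulty is that the process must be stopped on the boundary in order to make $\Lambda$ integrable. This produces the term $F\,d\psi$, which is not a measure when $\partial Q$ is nonrectifiable. For this reason we work with a primitive of $g$ (Proposition \ref{boundaryvalues}).

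A boundary condition that holds only almost everywhere usually leaves room for singular solutions, which one might expect to describe different behaviors at corners and cusps. Positivity rules them out. The argument of a Pick function is a {\em bounded} harmonic function, so it is determined by its values almost everywhere. This yields an explicit Green function, the same for all solutions (Proposition \ref{dynkin}). Uniqueness then follows by a resolvent argument.

\subsection{The occupation density near the boundary}\label{boundary}

This subsection is purely analytic. Let $Q$ be any Jordan domain, $\psi:\HH\rightarrow Q$ a conformal map, and $V\subset\partial Q$ a closed set with $\psi(\infty)\notin V$. Let $G\geq0$ be harmonic and integrable in $Q$. Let $\kappa$ be a finite signed measure on $\partial Q$, and $\lambda$ a $\C$-valued Radon measure on $\partial Q\setminus V$. Suppose that
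\begin{equation}\label{BAR}
\frac12\int_QG\,\Delta u\,dx+\int\langle\nabla u,d\lambda\rangle=\int u\,d\kappa
\end{equation}
for every real $u\in C^\infty(\R^2)$ that is locally constant in a neighborhood of $V$. Set $F(t):=\kappa(\psi((-\infty,t]))$, and let $\hat\lambda$ be the image of $\lambda$ under $\psi^{-1}$.

\begin{proposition}\label{boundaryvalues}
There are a holomorphic function $v$ in $Q$, with $\Im v'=G/2$, and a function $\Gamma$ on $\R\setminus\psi^{-1}(V)$, with $d\Gamma=d\hat\lambda-\psi\,dF$, such that the following hold on every compact interval $J\subset\R\setminus\psi^{-1}(V)$.
\begin{itemize}
\item[(i)] $v\circ\psi$ is bounded near $J$, and tends to $\Gamma(t)+\psi(t)F(t)$ at all but countably many $t\in J$.
\item[(ii)] Let $g:=v'\circ\psi$. For almost every $t\in J$,
\begin{equation}\label{relation}
\big(g(\zeta)-F(t)\big)\psi'(\zeta)\rightarrow\frac{d\hat\lambda}{dt}(t)\qquad\mbox{as }\zeta\rightarrow t\mbox{ nontangentially.}
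\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
{\em Step 1: cutting the domain.} For a Borel set $E\subseteq\overline Q$, define a distribution on $\R^2\setminus V$ by
\[T_E(u):=\frac12\int_{E\cap Q}G\,\Delta u\,dx+\int_E\langle\nabla u,d\lambda\rangle-\int_Eu\,d\kappa,\]
and extend it linearly to complex $u$. By (\ref{BAR}), $T_E$ is supported in the boundary of $E$ relative to $\overline Q$.

For $t\in\R\setminus\psi^{-1}(V)$, let $c$ be a crosscut of $Q$ from $\psi(t)$ to $\psi(\infty)$, endpoints included. We always take $c$ smooth inside $Q$ and ending with $\psi(i[R,\infty])$ for some $R$. Let $E_c$ be the union of the arc $\psi((-\infty,t])$ and the component of $Q\setminus c$ adjacent to it. This component lies to the left of $c$. The distribution $T_c:=T_{E_c}$ is supported in the compact set $c$, so it acts on all smooth functions.

Take $\chi\in C_c^\infty(\R^2\setminus V)$ equal to $1$ near $c$. Outside a neighborhood of $c$, the two sides of $c$ in $\overline Q$ are at a positive distance from each other. So we may apply (\ref{BAR}) to a function that equals $1-\chi$ near $E_c$ and $0$ near $\overline Q\setminus E_c$. This gives $T_c(1)=-F(t)$.

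Let $\Gamma(t)$ be the value of $T_c$ on the identity function $y\mapsto y$. Suppose that $c'$ starts at $\psi(t')$, where $t'\geq t$ and $[t,t']$ does not meet $\psi^{-1}(V)$. Then $\one_{E_{c'}}-\one_{E_c}$ vanishes near $V$, so $T_{c'}-T_c$ can be evaluated on the identity directly from the definition. The result is
\[\Gamma(t')-\Gamma(t)=\hat\lambda((t,t'])-\int_{(t,t']}\psi\,dF.\]
In particular $\Gamma(t)$ does not depend on $c$. Writing $\ell_z(y):=y-z$, we have
\begin{equation}\label{total}
T_c(\ell_z)=\Gamma(t)+zF(t).
\end{equation}

{\em Step 2: the function $v$.} By Green's formula, for $u$ supported in $Q$,
\[T_c(u)=\int_c\Theta(u),\qquad\Theta(u):=\tfrac12(G\,\partial_nu-u\,\partial_nG)\,ds,\]
where $n$ is the normal to the right of $c$, so that $n\,ds=-i\,dy$. Let $v_0$ be holomorphic in $Q$ with $\Im v_0'=G/2$. The Cauchy--Riemann equations give $-\frac12\partial_nG\,ds=d\Re v_0'$ along $c$. Therefore
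\begin{equation}\label{exact}
\Theta(\ell_z)=-i\Im v_0'\,dy+\ell_z\,d\Re v_0'=d\big(\ell_z\Re v_0'-v_0\big).
\end{equation}

For $z\in c\cap Q$, let $c_z$ be the part of $c$ from $z$ to $\psi(\infty)$. Its contribution to $T_c$ is
\[T_c^z(u):=T_c(\chi_\infty u)+\int_{c_z}\Theta((1-\chi_\infty)u),\]
where $\chi_\infty$ is any smooth function with sufficiently small support that equals $1$ near $\psi(\infty)$. If $z_1\in c_z$ lies in the interior of the terminal piece $\psi(i[R,\infty])$, then by (\ref{exact})
\[T_c^z(\ell_z)=v_0(z)+\big[T_c^{z_1}(\ell_z)+(z_1-z)\Re v_0'(z_1)-v_0(z_1)\big].\]
As a function of $z$, the bracket has the form $\alpha_0+\alpha_1z$ with $\alpha_1$ real. By (\ref{exact}) it does not depend on $z_1$. Hence it does not depend on $c$ either, because any two of our crosscuts coincide near $\psi(\infty)$. Set $v(z):=v_0(z)+\alpha_0+\alpha_1z$. Then $\Im v'=G/2$, and
\begin{equation}\label{far}
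T_c^z(\ell_z)=v(z)\qquad\mbox{for all }c\mbox{ and all }z\in c\cap Q.
\end{equation}

{\em Step 3: the initial piece of the crosscut.} Let $z\in Q$ be close to $\psi(J)$, let $x=\psi(t)$ be a point of $\partial Q$ nearest to $z$, and let $\epsilon:=|z-x|$. Choose a crosscut $c$ that begins with the segment $S:=[x,z)$.

The crosscut may have to return to $B_\epsilon(x)$ later, so we isolate the contribution of $S$ as follows. The set $\overline Q\setminus\{x\}$ is simply connected. Let $\vartheta(y)$ be the continuous branch of $\arg((y-x)/(z-x))$ on it that vanishes on the segment, and set $E':=\{x\}\cup\{\vartheta>0\}$. Within $B_\epsilon(x)$, $\vartheta$ vanishes only on $S$. So, within this ball, $T_{E'}$ is supported in $S$.

The sets $E'$ and $E_c$ agree in a neighborhood of $S$. This is clear at the points of $S$ other than $x$. Now let $L$ be one of the two Jordan domains that make up $Q\setminus c$. Since $\overline L$ is a topological disc, every point of $\overline L\setminus c$ close to $x$ can be joined, within $(\overline L\setminus c)\cap B_\epsilon(x)$, to a point immediately beside $S$. Along such a path $\vartheta$ does not change sign. Hence the two sets also agree near $x$.

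Let $\chi$ be a smooth cutoff at scale $\epsilon$, equal to $1$ on $B_{\epsilon/2}(x)$ and supported in $B_{3\epsilon/4}(x)$. Since $T_c=T_{E'}$ near $S$, (\ref{total}) and (\ref{far}) give
\[\Gamma(t)+zF(t)-v(z)=T_{E'}(\chi\ell_z)+\int_S\Theta((1-\chi)\ell_z).\]
For the first term, note that $|\chi\ell_z|\leq2\epsilon$, $|\nabla(\chi\ell_z)|\leq C$ and $|\Delta(\chi\ell_z)|\leq C/\epsilon$. The second term involves only points within distance $\epsilon/2$ of $z$. Since $B_\epsilon(z)\subset Q$, Harnack's inequality and the mean value property give, at such points,
\[G+\epsilon|\nabla G|\leq CG(z)\leq C\epsilon^{-2}\int_{B_\epsilon(z)}G.\]
Consequently
\begin{equation}\label{error}
|v(z)-\Gamma(t)-zF(t)|\leq C\Big(\frac1\epsilon\int_{Q\cap B_{2\epsilon}(x)}G+|\lambda|(B_\epsilon(x))+\epsilon\Big).
\end{equation}

{\em Step 4: proof of (i).} Fix $\chi_0\in C_c^\infty(\R^2\setminus V)$, with $\chi_0\geq0$ and $\chi_0=1$ near $\psi(J)$. Apply (\ref{BAR}) to
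\[u(y):=\epsilon\,\chi_0(y)\log(\epsilon^2+|y-x|^2).\]
The Laplacian of the logarithm is $4\epsilon^2/(\epsilon^2+|y-x|^2)^2$. It is positive everywhere and at least $4/(25\epsilon^2)$ on $B_{2\epsilon}(x)$. The terms that contain derivatives of $\chi_0$ are $O(\epsilon)$. It follows that the right hand side of (\ref{error}) is at most
\[C\int\chi_0(y)\min\Big(1,\frac\epsilon{|y-x|}\Big)|\lambda|(dy)+C\epsilon\log\frac1\epsilon.\]
This is bounded. It tends to zero as $z\rightarrow\psi(t_0)$, $t_0\in J$, unless $\psi(t_0)$ is an atom of $\lambda$. Since $t\rightarrow t_0$, and $\Gamma$ and $F$ have only countably many discontinuities, (i) follows.

{\em Step 5: proof of (ii).} At almost every interior point $t_0$ of $J$, the distribution functions of $\hat\lambda$ and $|dF|$ have finite derivatives. Fix such a point. By (i), the holomorphic function $v\circ\psi-F(t_0)\psi$ is bounded near $J$. Apart from a countable set, its boundary values are
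\begin{equation}\label{bdryfn}
\Gamma(t_0)+\int_{t_0}^td\hat\lambda+\int_{t_0}^t\big(\psi(t)-\psi(s)\big)dF(s).
\end{equation}
Because $\psi$ is continuous, the last term is $o(|t-t_0|)$. So (\ref{bdryfn}) is differentiable at $t_0$, with derivative $(d\hat\lambda/dt)(t_0)$.

The function $v\circ\psi-F(t_0)\psi$ differs from the Poisson integral of (\ref{bdryfn}) over $J$ by a function that extends harmonically across the interior of $J$ and vanishes there. By Fatou's theorem (\cite{Zyg59}, Chapter III, Section 7), the horizontal derivative of a Poisson integral converges nontangentially to the derivative of the boundary function, wherever the latter exists. This is (\ref{relation}).
\end{proof}

\subsection{The Green function}\label{green}

Let $Q$ be a cell. By Lemma \ref{isothermal} we may assume that $\sigma=\mathrm{Id}$, that $b=0$, and that $\psi^{-1}(N)$ is a Lebesgue null set. For $\xi\in\HH$, let $\omega_\xi(t):=\pi^{-1}\arg(\xi-t)$, the harmonic measure of $(-\infty,t]$ at $\xi$. Define
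\begin{equation}\label{kernel}
\mathcal G(\xi,\zeta):=\frac1\pi\log\Big|\frac{\zeta-\bar\xi}{\zeta-\xi}\Big|-2\Im\frac{\St[\omega_\xi\rho](\zeta)}{\St[\rho](\zeta)},
\end{equation}
and, for $w\in C_c(Q)$ and $x\in Q$,
\[Uw(x):=\int_Q\mathcal G(\varphi(x),\varphi(y))\,w(y)\,dy.\]
Write $U=U_0+U_1$, according to the two terms in (\ref{kernel}). Thus $U_0$ is the Green operator of Brownian motion killed on $\partial Q$.

For a stopped solution $X$, set $Y:=\varphi(X)$ and
\[\mathcal T:=\{t>0:\P(X(t)\in\partial D,\ t<\tau)=0\}.\]
By Lemma \ref{zerotime}, $\mathcal T$ contains almost every $t>0$.

\begin{proposition}\label{dynkin}
For every stopped solution starting at $x\in Q$, every $w\in C_c(Q)$ and every $t\in\mathcal T$,
\[\E\Big[\int_0^{t\wedge\tau}w(X(s))ds\Big]=Uw(x)-\E\big[Uw(X(t));\,t<\tau\big].\]
\end{proposition}

\begin{proof}
Let $\eta_s:=\inf\{r\geq s\wedge\tau:X(r)\in\partial Q\}$. Since $X$ is a Brownian motion while it is in $Q$, we have $\E[\eta_t]<\infty$.

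There is a continuous $\chi_*\geq0$, strictly positive off $V$, such that $\int_0^s\chi_*(X)d\Lambda<\infty$ for all $s$, almost surely. Indeed, let $\chi_j$ be continuous functions with values in $[0,1]$ that vanish near $V$ and increase to $\one_{V^c}$. By the Borel--Cantelli lemma we can take $\chi_*=\sum_jc_j\chi_j$, where $0<c_j<2^{-j}$ is so small that $\P(c_j\int_0^j\chi_j(X)d\Lambda>2^{-j})<2^{-j}$. Set
\[S_n:=\eta_t\wedge\inf\Big\{s:\int_0^s\chi_*(X)d\Lambda\geq n\Big\}.\]
Then $S_n\geq\eta_0$ and $X(S_n)\in\partial Q$. Moreover, almost surely, $S_n=\eta_t$ for large $n$.

The measure $\E[\int_{\eta_0}^{S_n}\one_{\{X(s)\in\cdot\}}ds]$ is finite, and it is carried by $Q$ by Lemma \ref{zerotime}. By It\^o's formula and Weyl's lemma, it has a harmonic density $G_n\geq0$. It\^o's formula also gives (\ref{BAR}), with $G=G_n$, with $V\cap\partial Q$ in place of $V$, and with
\[\lambda:=\E\Big[\int_{\eta_0}^{S_n}\one_{\{X(s)\in\cdot\}}dK(s)\Big],\qquad\kappa:=\mathcal L(X(S_n))-\mathcal L(X(\eta_0)).\]
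Here $F=F_n-\omega_{\varphi(x)}$, where $F_n(r):=\P(Y(S_n)\in(-\infty,r])$. In particular, $F$ has no downward jumps.

Let $g$ be given by Proposition \ref{boundaryvalues}. It is a Pick function, so it has finite nontangential limits $g(r)$ almost everywhere. Consider the set on which $g(r)\neq F(r)$. By (\ref{relation}), $\psi'$ has a finite nontangential limit at almost every point of this set. By the Luzin--Privalov theorem, this limit is almost everywhere nonzero.

On the other hand, $d\hat\lambda/dr=0$ for $|r|>1$. For almost every $r\in(-1,1)$, $d\hat\lambda/dr$ is a nonnegative multiple of $\gamma(\psi(r))$, by Definition \ref{solution}(c) and because $\psi^{-1}(N)$ is null. Since $\Im g\geq0$, comparison with (\ref{beta}) yields
\begin{equation}\label{RH}
g-F\in e^{i\beta}[0,\infty)\ \mbox{ a.e. on }(-1,1),\qquad g=F\ \mbox{ a.e. on }\R\setminus[-1,1].
\end{equation}
By Lemma \ref{riemannhilbert}, $F_n$ has no jump at any atom of $\rho$, and
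\begin{equation}\label{Gn}
G_n\circ\psi=2\Im\frac{\St[(F_n-\omega_{\varphi(x)})\rho]}{\St[\rho]}.
\end{equation}

As $n\rightarrow\infty$, $F_n$ converges uniformly to the distribution function of $Y(\eta_t)$. Since $t\in\mathcal T$, this function is
\[r\mapsto\E[\omega_{Y(t)}(r);\,t<\tau]+\P(\tau\leq t,\ Y(\tau)\in(-\infty,r]).\]
The second term is constant on $[-1,1)$, and it has no jump at $1$ if $\rho(\{1\})>0$. So it is $\rho$-a.e. constant and contributes nothing to the imaginary part in (\ref{Gn}). Letting $n\rightarrow\infty$, we obtain
\[\E\Big[\int_{\eta_0}^{\eta_t}w(X)ds\Big]=U_1w(x)-\E[U_1w(X(t));\,t<\tau].\]
It remains to add $\E[\int_0^{\eta_0}w(X)ds]=U_0w(x)$ and to subtract $\E[\int_{t\wedge\tau}^{\eta_t}w(X)ds]=\E[U_0w(X(t));t<\tau]$.
\end{proof}

\subsection{Uniqueness}

\begin{theorem}\label{main}
Assume Conditions \ref{domcond}, \ref{eqcond} and \ref{dircond}.
\begin{itemize}
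\item[(i)] If $x\in\overline D$ is not a branch point, in particular if $x\in D$, then all solutions starting at $x$ have the same distribution.
\item[(ii)] If $x$ is a branch point, then, of any three distributions of solutions starting at $x$, one is a convex combination of the other two.
\end{itemize}
The same statements hold for stopped solutions in a cell.
\end{theorem}

\begin{proof}
{\em Step 1: one dimensional distributions.} We use the setting of Section \ref{green}. Let $X$ be a stopped solution starting at $x\in Q\cup I$, let $w\in C_c(Q)$ and let $u:=Uw$. By Lemma \ref{potential}(i), $u$ is bounded. Apply Proposition \ref{dynkin} to the conditional distributions at times $s\in\mathcal T$. It follows that
\[M(t):=u(X(t))\one_{\{t<\tau\}}+\int_0^{t\wedge\tau}w(X(s))ds,\qquad t\in\mathcal T,\]
is a martingale. Its expectation is
\[\bar u:=\lim_{s\downarrow0,\ s\in\mathcal T}\E[u(X(s));\,s<\tau].\]
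If $x\in Q$, then $\bar u=u(x)$. If $x=\psi(t_0)\in I$, then $\omega_\xi(r)\rightarrow\one_{\{r>t_0\}}$ as $\xi\rightarrow t_0$, for every $r\neq t_0$. So Lemma \ref{potential}(i) gives
\begin{equation}\label{ubar}
\bar u=\int_{(t_0,1]}R_w\,d\rho+p\,R_w(t_0)\rho(\{t_0\}),
\end{equation}
where $p\in[0,1]$ is any limit point of $\E[\omega_{Y(s)}(t_0);s<\tau]$ as $s\downarrow0$ in $\mathcal T$. Thus $\bar u$ is the same for all solutions, unless $x$ is a branch point. In that case it depends on the solution only through $p$.

Let $f,q\in C_c(Q)$ be nonnegative. By Lemma \ref{potential}(iii), there is $w\in C_c(Q)$ such that $u=Uw$ satisfies $w+qu=f$ and $0\leq u\leq Uf$. Set $e(t):=\exp(-\int_0^tq(X(s))ds)$. Since $\mathcal T$ has full measure, the martingale property gives, for $t\in\mathcal T$,
\[\E[e(t)M(t)]=\bar u+\E\Big[\int_0^te'(s)M(s)ds\Big].\]
After an integration by parts, this reads
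\[\bar u=\E\Big[\int_0^{t\wedge\tau}e(s)f(X(s))ds\Big]+\E[e(t)u(X(t));\,t<\tau].\]

Now let $q=q_j$ increase to a constant $\theta>0$ on $Q$, and let $u_j$ be the corresponding functions. The last term has upper limit at most $e^{-\theta t}\sup Uf$. Letting first $j$ and then $t$ go to infinity, we get
\[\E\Big[\int_0^\tau e^{-\theta s}f(X(s))ds\Big]=\lim_{j\rightarrow\infty}\bar u_j.\]
Hence the left hand side is determined by $x$ (and $p$). By Lemma \ref{zerotime}, the same is then true for every $f\in C(\overline Q)$. By uniqueness of Laplace transforms and right continuity in $t$, the measures $\P(X(t)\in\cdot\,,t<\tau)$, $t\geq0$, are determined by $x$ (and $p$).

{\em Step 2: stopped solutions.} Take two stopped solutions with the same $x$ (and a common $p$). Let $t_1<t_2<\cdots$ be times that belong to the set $\mathcal T$ of both. Suppose that the two processes, killed at $\tau$, have the same joint distribution at $t_1,\dots,t_n$. Given these values, on $\{t_n<\tau\}$, both continue as stopped solutions from the same point of $Q$. By Step 1, the joint distributions also agree at $t_1,\dots,t_{n+1}$. Since such times are dense and the paths are continuous, the two stopped solutions have the same distribution.

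Given three stopped solutions starting at a branch point, choose one sequence $s\downarrow0$ along which all three values of $p$ exist as limits. The middle value is also attained by a mixture of the other two solutions. This proves (ii) for stopped solutions.

{\em Step 3: localization.} Since there are only countably many branch points, each point of $\partial D$ lies in the arc $I$ of a cell for which the endpoints of $I$ are not branch points. The corresponding sets $Q\cup I$, together with the open discs whose closures lie in $D$, form a relatively open cover of $\overline D$. In the discs, uniqueness up to the exit time is classical (\cite{SV79}).

Choose a countable subcover. Assign to each $y\in\overline D$, measurably, a member $O(y)$ of it, in such a way that the distance from $y$ to $\overline D\setminus O(y)$ is bounded away from zero on compact sets. Let $\tau_0:=0$, and let $\tau_{n+1}$ be the first exit time from $O(X(\tau_n))$ after $\tau_n$. By continuity of the paths, $\tau_n\rightarrow\infty$. For $n\geq1$, $X(\tau_n)$ is not a branch point. So, by conditioning and Step 2, the distribution of $X(\cdot\wedge\tau_1)$ determines that of $X(\cdot\wedge\tau_n)$ for every $n$. Both assertions follow.
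\end{proof}

Remark \ref{nobranch} now gives the following.

\begin{corollary}\label{piecewise}
Suppose that $\partial D$ is $C^1$ outside a locally finite set $N$, and that $\langle\gamma,\nu\rangle$ is bounded below by a positive constant on bounded subsets of $\partial D\setminus N$. Then, for every $V\subseteq N$, uniqueness in distribution holds for every initial distribution.
\end{corollary}

\subsection{Nonuniqueness at a branch point}\label{example}

\begin{proposition}
Let $D=\HH$, $\sigma=\mathrm{Id}$, $b=0$ and $N=V=\emptyset$. For $x_1\neq0$, let $\gamma(x_1,0)$ be the unit vector in the direction $(1/x_1,1)$, and let $\gamma(0)=(0,1)$. Then $0$ is a branch point, and there are two solutions starting at $0$ with different distributions.
\end{proposition}

\begin{proof}
In the coordinate $x_1$ we have $\beta(s)=\pi-\beta(-s)=\arctan s$ for $s>0$, so (\ref{test}) holds. Set $L(t):=-\min_{s\leq t}W_2(s)$ and $X_2:=W_2+L$. We must solve $dX_1=dW_1+dL/X_1$.

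Almost surely, $L(t)\geq t^{2/3}$ and $|W_1(t)|\leq t^{2/5}$ for small $t$. So the stopping time $S:=1\wedge\inf\{t>0:|W_1(t)|>\sqrt{L(t)}/2\}$ is positive. For $\delta>0$, solve
\[dA_\delta=\frac{dL}{A_\delta+W_1},\qquad A_\delta(0)=\delta.\]
On $[0,S]$, as long as $A_\delta\geq\sqrt L$, we have $\frac43dL\leq d(A_\delta^2)\leq4\,dL$. Hence $A_\delta$ exists and satisfies $A_\delta^2\geq\delta^2+L$ on all of $[0,S]$.

As $\delta\downarrow0$, $A_\delta$ decreases to a process $A\geq\sqrt L$. The integrands are bounded by $2/\sqrt L$, so $A=\int dL/(A+W_1)$ by dominated convergence. Thus $X_1:=A+W_1$ gives a solution on $[0,S]$, with $X_1>0$ on $(0,S]$.

Away from $0$ the data are smooth, so the solution can be continued until it reaches $0$ or infinity. Since $d|X|^2=2\langle X,dW\rangle+2dt+2dL$, it does not explode. Since $\log|X|$ is a local martingale plus a nondecreasing process, it does not reach $0$. The mirror image $(-X_1,X_2)$ is a second solution.
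\end{proof}

\section{Existence}\label{existence}

In this section $D$ is a Jordan domain, $\psi$ maps the unit disc $\DD$ conformally onto $D$, and $\varphi:=\psi^{-1}$. We state the criterion for Brownian motion. By Lemma \ref{isothermal}, applied to $\Xi(D)$ it gives existence for general coefficients.

\begin{theorem}\label{exist}
Let $\sigma=\mathrm{Id}$ and $b=0$. The following are equivalent.
\begin{itemize}
\item[a)] There is a stationary solution such that $\E[\int_0^1\chi(X)d\Lambda]<\infty$ for every continuous $\chi\geq0$ that vanishes near $V$.
\item[b)] There is a holomorphic function $f$ in $\DD$, with $\Re f>0$, such that:
\begin{itemize}
\item[(i)] $\Re f$ does not extend continuously by zero to any arc of $\partial\DD$;
\item[(ii)] $\int_\DD\Re f\,|\psi'|^2<\infty$;
\item[(iii)] on each closed arc disjoint from $\psi^{-1}(V)$, the functions $\zeta\mapsto-\zeta f(r\zeta)\psi'(r\zeta)$ converge in $L^1$ as $r\uparrow1$, and the limit is almost everywhere a nonnegative multiple of $\gamma(\psi(\zeta))$.
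\end{itemize}
\end{itemize}
In this case the stationary density is proportional to $\Re f\circ\varphi$. Moreover, for every $x\in D$ there is a solution starting at $x$, and it is unique in distribution.
\end{theorem}

\begin{remark}
There is only one candidate for $f$, up to a positive factor. Indeed, by (iii), the boundary values of the bounded harmonic function $\arg f$ are the angles from the normal $-\zeta\psi'/|\psi'|$ to $\gamma$. If $V=\emptyset$, the convergence in (iii) means that $f\psi'\in H^1$.
\end{remark}

\begin{proof}
{\em a) implies b).} By Lemma \ref{zerotime}, It\^o's formula and Weyl's lemma, the stationary distribution has a positive harmonic density $G$. It satisfies (\ref{BAR}) with $Q=D$, $\kappa=0$ and $\lambda=\E[\int_0^1\one_{\{X\in\cdot\}}dK]$. Transfer Proposition \ref{boundaryvalues} to the disc, and set $f:=-2i\,v'\circ\psi$. Then $\Re f=G\circ\psi$, so (ii) holds. By (\ref{relation}) and the Luzin--Privalov theorem, $f$ does not depend on which boundary point plays the role of infinity.

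The angular derivative of $v\circ\psi$ is $-\frac12\zeta f\psi'$. This is a holomorphic function of polynomial growth, so it has a boundary distribution whose negative Fourier coefficients vanish. By Proposition \ref{boundaryvalues}(i), that distribution equals $\hat\lambda$ off $\psi^{-1}(V)$. Hence, if $\chi$ is smooth and supported off $\psi^{-1}(V)$, the negative Fourier coefficients of $\chi\hat\lambda$ decay rapidly. By the theorem of F. and M. Riesz, $\chi\hat\lambda$ is absolutely continuous. This gives (iii).

Suppose that (i) fails on some arc, and let $O$ be a small disc centered at an interior point of the arc. Let $Y:=\varphi(X)$, let $S$ be the hitting time of $\partial D$, and let $S':=\inf\{t\geq S:Y(t)\notin O\}$. Take a smooth convex function $p_\delta$ with $p_\delta=0$ on $[0,\delta]$, $p_\delta'=1$ on $[2\delta,\infty)$ and $p_\delta''\leq2/\delta$. Set $u_\delta(\zeta):=p_\delta(-\log|\zeta|)$. By It\^o's formula and stationarity,
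\[\E[u_\delta(Y(S'\wedge t));\,S\leq t]\leq\frac t2\int_{O\cap\DD}\Re f\,\Delta u_\delta\rightarrow0\qquad\mbox{as }\delta\rightarrow0.\]
So $X$ stays on $\partial D$ during $[S,S']$. Since $\P(S'>S)>0$, this contradicts Lemma \ref{zerotime}.

{\em b) implies a).} Let $G:=\Re f\circ\varphi$, normalized so that $\int_DG=1$. On the boundary of the smooth domain $D_r:=\psi(r\DD)$, consider the vector measure
\[\lambda_r:=\tfrac i2(f\circ\varphi)\,dz=-\tfrac12\zeta f(\zeta)\psi'(\zeta)\,d\vartheta,\qquad z=\psi(\zeta),\quad\zeta=re^{i\vartheta}.\]
Its direction $\gamma_r$ is smooth, and it is strictly oblique because $\Re f>0$. Green's formula and an integration by parts along $\partial D_r$ show that $G$ and $\lambda_r$ satisfy (\ref{BAR}) in $D_r$, with $\kappa=0$.

Apply this identity to resolvents of smooth functions. It follows that $G$ is an invariant density for the classical reflecting Brownian motion $X^r=X^r(0)+W^r+K^r$ in $D_r$ with direction $\gamma_r$. Take $X^r$ stationary. Since $\langle\nabla u,\gamma_r\rangle$ can be any smooth function on $\partial D_r$, comparing (\ref{BAR}) with It\^o's formula gives
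\begin{equation}\label{revuz}
\E\Big[\int_0^1\one_{\{X^r\in\cdot\}}dK^r\Big]=\lambda_r\Big/\int_{D_r}G.
\end{equation}

To prove tightness, consider $u(\zeta):=\Im\int^\zeta dz/(zf(z))$ on the universal cover of $\DD\setminus\{0\}$. This function is harmonic, its derivative in the direction $-\zeta f$ is zero, and its angular derivative is $\Re(1/f)>0$. By (i) and Schwarz reflection, the boundary measure of $\Re(1/f)$ charges every arc. So, as $|\zeta|\rightarrow1$, $u$ converges to a strictly increasing function of the angle, at its points of continuity. Consequently, for each $\epsilon>0$ there is $c_\epsilon>0$ such that, for all small $\delta$, $u$ changes by at least $c_\epsilon$ along every path in $\{|\zeta|>1-\delta\}$ whose argument changes by $\epsilon$.

While $|\varphi(X^r)|>1-\delta$, the increments of $u(\varphi(X^r))$ are those of the martingale
\[\int_0^t\one_{\{|\varphi(X^r)|>1-\delta\}}\langle\nabla(u\circ\varphi)(X^r),dW^r\rangle.\]
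By stationarity, its variance at time $T$ is at most
\[CT\int_{\{1-\delta<|\zeta|<1\}}\frac{\Re f}{|f|^2}=CT\int_{\{1-\delta<|\zeta|<1\}}\Re\frac1f\leq CT\delta.\]
Given $\epsilon'>0$, choose $\epsilon$ by the uniform continuity of $\psi$. Then, for small $\delta$ and outside an event of probability at most $CT\delta/c_\epsilon^2$, every piece of the path $X^r|_{[0,T]}$ of diameter at least $\epsilon'$ meets $\psi(\{|\zeta|\leq1-\delta\})$. For $r$ near $1$, this compact set is at distance at least some $d_\delta>0$ from $\partial D_r$. So $W^r$ oscillates by at least $\min(\epsilon'/2,d_\delta)$ on the corresponding time interval. Tightness of $\{X^r\}$ follows.

Let $(X,W,K)$ be a limit point as $r\uparrow1$. Then $X$ is stationary with density $G$, so it spends no time on $\partial D$. The process $W$ is a Brownian motion for the joint filtration, and $K$ is locally constant on $\{t:X(t)\in D\}$. Let $\chi\geq0$ be continuous and zero near $V$, and let $e:\overline D\rightarrow\R^2$ be continuous with $|e|<1$. The functional $\int_0^1\chi(X)(|dK|-\langle e(X),dK\rangle)$ is lower semicontinuous under uniform convergence of $(X,K)$. By Fatou's lemma, (\ref{revuz}) and (iii),
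\[\E\Big[\int_0^1\chi(X)\big(d\Lambda-\langle e(X),dK\rangle\big)\Big]\leq\int\chi\,(1-\langle e,\gamma\rangle)\,d\mu,\]
where $\mu$ is the limit of $|\lambda_r|$, a Radon measure on $\partial D\setminus V$.

Taking $e=0$ shows that $K$ has locally finite variation off $V$, and that $\E[\int_0^1\one_{\{X\in\cdot\}}d\Lambda]\leq\mu$. Now let $e\rightarrow\gamma$ $\mu$-almost everywhere. By dominated convergence, $dK=\gamma(X)d\Lambda$ off $V$. So $X$ is a solution as in a).

Conditioning on $X(0)$ gives solutions starting at almost every point of $D$. To start at a given $x\in D$, run a Brownian motion until it leaves a small disc centered at $x$, with an independent, uniformly distributed radius. The exit position has a density, so we can continue with one of those solutions. Uniqueness is Theorem \ref{main}.
\end{proof}

As an application, let $\partial D$ be a Jordan curve made of finitely many $C^1$ arcs. Let $\gamma$ be Borel, with $\inf\langle\gamma,\nu\rangle>0$, and suppose that it has one-sided limits at each vertex. At a vertex $p$, let $\alpha\in[0,2\pi]$ be the opening angle. Let $\theta_1$ and $\theta_2$ be the limiting angles between $\gamma$ and the normal on the two sides, counted as positive when $\gamma$ leans toward $p$. All three angles are measured after applying the linear map $\sigma(p)^{-1}$.

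\begin{corollary}\label{corners}
Suppose that $\theta_1+\theta_2<2\alpha$ at every vertex. Let $N$ be the set of vertices, and let $V$ consist of those at which $\theta_1+\theta_2\geq\alpha$. Then for every $x\in D$ there is a solution starting at $x$, and it is unique in distribution.
\end{corollary}

\begin{proof}
The hypotheses are preserved by $\Xi$, so we can take $\sigma=\mathrm{Id}$ and $b=0$. Let $f$ be a holomorphic function whose argument is the Poisson integral of the angle from $\nu$ to $\gamma$. Then $\sup|\arg f|<\pi/2$, which gives (i). The function $\arg\psi'$ is the Poisson integral of its boundary values, which are given by the direction of the tangent (\cite{Pom92}, Section 3.5). At the preimage $\zeta_0$ of a vertex, the boundary values of $\arg\psi'$ jump by $\pi-\alpha$, and those of $\arg f$ jump by $\theta_1+\theta_2$.

We use two facts about a holomorphic function $h$ with $\Im h$ bounded. If $q\sup|\Im h|<\pi/2$, then $e^h\in H^q$ (\cite{Zyg59}, Chapter VII, Section 2). If $\Im h$ has constant boundary values on an arc, then $h$ extends analytically across it. Split the boundary values of $\arg f$ and $\arg\psi'$ into a jump, a uniformly small part, and a part that is constant near $\zeta_0$. We find that, for each $q<\infty$, in some neighborhood of $\zeta_0$,
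\[f=(\zeta-\zeta_0)^{-(\theta_1+\theta_2)/\pi}h_1,\qquad\psi'=(\zeta-\zeta_0)^{\alpha/\pi-1}h_2,\]
where $h_1$ and $h_2$ are products of $H^q$ functions and functions analytic at $\zeta_0$. Near any other point of $\partial\DD$, $\psi'$ itself is such a product, while $f\in H^{q_0}$ for some $q_0>1$. H\"older's inequality now gives (ii), because $\theta_1+\theta_2<2\alpha$. It also gives (iii), because $\theta_1+\theta_2<\alpha$ at the vertices outside $V$.
\end{proof}

For Brownian motion in a wedge with constant angles, $\theta_1+\theta_2<2\alpha$ is the necessary and sufficient condition of \cite{VW85}.

\section{Technical lemmas}\label{technic}

\begin{lemma}\label{zerotime}
Every solution satisfies $\int_0^\infty\one_{\partial D}(X(s))ds=0$ almost surely. The same holds for stopped solutions up to time $\tau$.
\end{lemma}

\begin{proof}
By Fubini's theorem, for almost every $t$, $K$ is almost surely differentiable at $t$ on the event $H:=\{X(t)\in\partial D\setminus V\}$. (For a stopped solution, intersect $H$ with $\{t<\tau\}$.) Fix such a $t$, and suppose that $\P(H)>0$. Conditionally on $H$, the processes
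\[Z_\epsilon(s):=\epsilon^{-1}\big(X(t+\epsilon^2s)-X(t)\big),\qquad0\leq s\leq1,\]
converge in distribution to $\sigma(X(t))B$, where $B$ is an independent Brownian motion. This limit charges every nonempty open set of paths starting at $0$.

Take a polygonal path that leaves $0$, winds once around $0$ and then crosses itself transversally. Let $\mathcal O$ be a small uniform neighborhood of it. Every path in $\mathcal O$ contains a loop that separates $0$ from infinity, and $\liminf_{\epsilon\rightarrow0}\P(Z_\epsilon\in\mathcal O\,|\,H)>0$.

By Condition \ref{domcond}, however, $X(t)$ is the endpoint of an arc that otherwise lies outside $\overline D$. The process cannot meet that part of the arc. So, on $H$, $Z_\epsilon\notin\mathcal O$ for all small $\epsilon$, a contradiction. Hence $\P(H)=0$, and Definition \ref{solution}(a) completes the proof.
\end{proof}

\begin{lemma}\label{atoms}
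Let $k\not\equiv0$ be any Pick function, and let $\beta\in[0,\pi]$ be the boundary values of its argument. Then $|k(t_0+iy)|/y$ has a limit in $(0,\infty]$ as $y\downarrow0$. The limit is finite if and only if (\ref{test}) holds.
\end{lemma}

\begin{proof}
The argument of $k(\zeta)/(\zeta-t_0)$ is the Poisson integral of $\beta-\pi\one_{(-\infty,t_0)}$. Taking conjugate functions,
\[\log\frac{|k(t_0+iy)|}y=\mbox{const}+\frac1\pi\int_0^\infty\Big(\frac s{s^2+y^2}-\frac s{s^2+1}\Big)\big[\beta(t_0+s)+\pi-\beta(t_0-s)\big]ds.\]
The assertion follows by monotone convergence.
\end{proof}

In the remaining lemmas, $\beta$, $k$, $m$ and $\rho$ are as in Section \ref{reduction}.

\begin{lemma}\label{riemannhilbert}
Let $F$ be a real, right continuous function of bounded variation on $\R$, with no downward jumps. Let $g$ be a Pick function that satisfies (\ref{RH}). Then $F$ is continuous at every atom of $\rho$, and
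\[g=\frac{\St[F\rho]}{\St[\rho]}.\]
\end{lemma}

\begin{proof}
In what follows $c$ is real. If $g$ is a real constant, we exclude that one value of $c$. Let $\beta_c\in[0,\pi]$ be the boundary values of $\arg(g-c)$. By (\ref{RH}), $g-F\in e^{i\beta}[0,\infty)$ almost everywhere on $\R$. Hence, almost everywhere,
\begin{equation}\label{order}
\beta_c\geq\beta\ \mbox{ on }\{F<c\},\qquad\beta_c\leq\beta\ \mbox{ on }\{F>c\}.
\end{equation}

Suppose that $t_0$ is an atom of $\rho$ and that $F(t_0-)<c<F(t_0)$. Since $\beta$ satisfies (\ref{test}), so does $\beta_c$, by (\ref{order}). Lemma \ref{atoms}, applied to $g-c$, then gives $g(t_0+iy)\rightarrow c$. This cannot hold for two values of $c$. Therefore $F$ is continuous at $t_0$.

Next consider
\[P_c:=\frac{g-c}k=(c-g)\,m.\]
Its argument is a bounded harmonic function with boundary values $\beta_c-\beta$. Take $c_0>\sup|F|$. By (\ref{order}), $P_{c_0}$ and $-P_{-c_0}$ are Pick functions. Their sum is $2c_0\St[\rho]$. So their Nevanlinna representations have no linear term, and their measures are at most $2c_0\rho$. Hence
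\[gm=\St[h\rho]+c_1,\]
with $h$ real and bounded and $c_1$ real. Since $m(t)\rightarrow0$ as $t\rightarrow\infty$, while $g=F$ is bounded there, we have $c_1=0$. In particular, $\Im P_c(t+iy)\,dt$ converges vaguely to $\pi(c-h)\rho$ as $y\downarrow0$.

Let $J$ be a bounded open interval on which $F<c$. Write $P_c=P'P''$, where
\[P'(\zeta):=\exp\Big(\frac1\pi\int_J\frac{\beta_c(t)-\beta(t)}{t-\zeta}dt\Big).\]
By (\ref{order}), $P'$ is a Pick function. The argument of $P''$ is bounded and vanishes on $J$, so $P''$ extends analytically across $J$ and is positive there. Thus, locally uniformly for $t\in J$,
\[\Im P_c(t+iy)=\Re P''\,\Im P'+O(y|P'|)\geq-Cy|P'(t+iy)|.\]
Because $P'$ is a Pick function, $y|P'(t+iy)|$ tends to zero boundedly and for almost every $t\in J$. Therefore $h\leq c$ $\rho$-a.e. on $J$. The same argument, applied to $-P_c$, shows that $h\geq c$ $\rho$-a.e. on every interval on which $F>c$.

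Using rational $c$ and rational intervals, we get $h=F$ $\rho$-a.e. on the set where $F$ is continuous. The remaining points form a countable set that contains no atom of $\rho$.
\end{proof}

\begin{lemma}\label{potential}
Let $U=U_0+U_1$ be as in Section \ref{green}, and let $w\in C_c(Q)$.
\begin{itemize}
\item[(i)] There is a continuous function $R_w$ on $[-1,1]$, with $\int R_wd\rho=0$, such that $U_1w(x)=\int\omega_{\varphi(x)}R_w\,d\rho$. Moreover, $U_0w$ is bounded and tends to $0$ at $\partial Q$.
\item[(ii)] $\sup_QUw\leq\sup_{\{w>0\}}(Uw)^+$, where the supremum over the empty set is $0$.
\item[(iii)] If $f,q\in C_c(Q)$ are nonnegative, then the equation $w+q\,Uw=f$ has a solution $w\in C_c(Q)$, and $0\leq Uw\leq Uf$.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf (i)} By Fubini's theorem we can take
\[R_w(t):=-2\Im\int_Q\frac{w(y)\,dy}{(t-\varphi(y))\,m(\varphi(y))}.\]
Then $\int R_wd\rho=-2\Im\int w=0$. The statement about $U_0$ is classical.

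{\bf (ii)} Formula (\ref{kernel}) makes sense for every probability measure $\rho$ on $[-1,1]$. Weak convergence of $\rho$ implies locally uniform convergence of $Uw$ in $Q$. So we may assume that $\rho$ has a smooth, positive density on $(-1,1)$.

Then, by (i), $u:=(Uw)\circ\psi$ is continuous on $\overline\HH\cup\{\infty\}$ and vanishes on the boundary outside $(-1,1)$. The function $m$ is smooth up to $(-1,1)$, with $\Im m>0$ there. Using $\partial_\xi\omega_\xi(t)=1/(2\pi i(\xi-t))$ and partial fractions, we compute
\[\partial_\xi\mathcal G(\xi,\zeta)=\frac{m(\xi)}{2\pi}\Big[\frac1{m(\bar\zeta)(\xi-\bar\zeta)}-\frac1{m(\zeta)(\xi-\zeta)}\Big].\]
For real $\xi$ the bracket is purely imaginary. So $u$ is $C^1$ up to $(-1,1)$, and its derivative there in the strictly inward direction $-1/m$ is zero.

Also $\frac12\Delta u=-|\psi'|^2\,w\circ\psi$. Hence $u$ is subharmonic wherever it exceeds the right hand side of (ii). If (ii) failed, $u$ would attain its maximum at such a point. The strong maximum principle excludes points of $\HH$, and Hopf's lemma excludes points of $(-1,1)$.

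{\bf (iii)} The operator $w\mapsto q\,Uw$ is compact on the space of continuous functions supported in a fixed compact set that contains the supports of $f$ and $q$. Suppose that $w+q\,Uw=0$. Then $Uw<0$ on $\{w>0\}$ and $Uw>0$ on $\{w<0\}$. By (ii), applied to $\pm w$, we get $Uw=0$, and so $w=0$. The Fredholm alternative now provides a solution for every $f$.

If $f\geq0$, then $Uw>0$ on $\{w<0\}$, so (ii), applied to $-w$, gives $Uw\geq0$. By (ii), $U$ also maps nonnegative functions to nonnegative functions. Hence $Uw=Uf-U(q\,Uw)\leq Uf$.
\end{proof}

\section{Notation}\label{notation}

\noindent $\HH$ is the open upper half plane, $\DD$ is the open unit disc, and $B_r(x)$ is the open disc with center $x$ and radius $r$. A Jordan domain is the bounded component of the complement of a Jordan curve.

\noindent $\langle\cdot,\cdot\rangle$ is the real scalar product in $\R^2=\C$, $\mathrm{Id}$ is the identity matrix, and $D\Xi$ is the Jacobian matrix of $\Xi$. We write $D^2$ for the Hessian and $\partial_\xi$ for the complex (Wirtinger) derivative.

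\noindent $C_c(Q)$ is the space of real continuous functions with compact support in $Q$, and $H^q$ is the Hardy space of $\DD$.

\noindent $\one_E$ is the indicator of $E$, and $\mathcal L(Z)$ is the distribution of $Z$.

\noindent For a measure $\lambda$, $|\lambda|$ is its variation. On $\R$, $d\lambda/dt$ is the density of its absolutely continuous part, and $\St[\lambda]$ is its Cauchy transform (\ref{rho}). Integrals over planar sets in which no measure is shown are taken with respect to area.

\noindent The constant $C$ may change from line to line.

\begin{thebibliography}{99}

\bibitem[Aronszajn and Donoghue(1956)]{AD56} N. Aronszajn and W. F. Donoghue. On exponential representations of analytic functions in the upper half-plane with positive imaginary part. {\em J. Analyse Math.} 5, 321--388, 1956.

\bibitem[Astala et al.(2009)]{AIM09} K. Astala, T. Iwaniec and G. Martin. {\em Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}. Princeton University Press, 2009.

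\bibitem[Burdzy et al.(2017)]{BCMR17} K. Burdzy, Z.-Q. Chen, D. Marshall and K. Ramanan. Obliquely reflected Brownian motion in nonsmooth planar domains. {\em Ann. Probab.} 45, 2971--3037, 2017.

\bibitem[Burdzy and Marshall(1993)]{BM93} K. Burdzy and D. Marshall. Non-polar points for reflected Brownian motion. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} 29, 199--228, 1993.

\bibitem[Costantini and Kurtz(2018)]{CK18} C. Costantini and T. G. Kurtz. Existence and uniqueness of reflecting diffusions in cusps. {\em Electron. J. Probab.} 23, 2018. arXiv:1710.06281.

\bibitem[Costantini and Kurtz(2024)]{CK24} C. Costantini and T. G. Kurtz. Localization for constrained martingale problems and optimal conditions for uniqueness of reflecting diffusions in 2-dimensional domains. {\em Stochastic Process. Appl.} 170, 2024. arXiv:2206.05621.

\bibitem[Dai and Williams(1995)]{DW95} J. G. Dai and R. J. Williams. Existence and uniqueness of semimartingale reflecting Brownian motions in convex polyhedrons. {\em Theory Probab. Appl.} 40, 1--40, 1995.

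\bibitem[DeBlassie(1996)]{DeB96} R. D. DeBlassie. Brownian motion in a wedge with variable reflection: existence and uniqueness. {\em Ann. Probab.} 24, 148--181, 1996.

\bibitem[DeBlassie and Toby(1993)]{DT93} R. D. DeBlassie and E. H. Toby. Reflecting Brownian motion in a cusp. {\em Trans. Amer. Math. Soc.} 339, 297--321, 1993.

\bibitem[Dupuis and Ishii(1993)]{DI93} P. Dupuis and H. Ishii. SDEs with oblique reflection on nonsmooth domains. {\em Ann. Probab.} 21, 554--580, 1993.

\bibitem[Harrison et al.(1985)]{HLS85} J. M. Harrison, H. J. Landau and L. A. Shepp. The stationary distribution of reflected Brownian motion in a planar region. {\em Ann. Probab.} 13, 744--757, 1985.

\bibitem[Harrison and Williams(1987)]{HW87} J. M. Harrison and R. J. Williams. Brownian models of open queueing networks with homogeneous customer populations. {\em Stochastics} 22, 77--115, 1987.

\bibitem[Kang and Ramanan(2017)]{KR17} W. Kang and K. Ramanan. On the submartingale problem for reflected diffusions in domains with piecewise smooth boundaries. {\em Ann. Probab.} 45, 404--468, 2017.

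\bibitem[Kang and Williams(2007)]{KW07} W. Kang and R. J. Williams. An invariance principle for semimartingale reflecting Brownian motions in domains with piecewise smooth boundaries. {\em Ann. Appl. Probab.} 17, 741--779, 2007.

\bibitem[Kerov(1998)]{Ker98} S. Kerov. Interlacing measures. {\em Amer. Math. Soc. Transl. Ser. 2} 181, 35--83, 1998.

\bibitem[Krylov(1980)]{Kry80} N. V. Krylov. {\em Controlled Diffusion Processes}. Springer, 1980.

\bibitem[Poltoratski(1993)]{Pol93} A. G. Poltoratski. Boundary behavior of pseudocontinuable functions. {\em Algebra i Analiz} 5, 189--210, 1993.

\bibitem[Pommerenke(1992)]{Pom92} Ch. Pommerenke. {\em Boundary Behaviour of Conformal Maps}. Springer, 1992.

\bibitem[Rogers(1991)]{Rog91} L. C. G. Rogers. Brownian motion in a wedge with variable skew reflection. {\em Trans. Amer. Math. Soc.} 326, 227--236, 1991.

\bibitem[Stroock and Varadhan(1979)]{SV79} D. W. Stroock and S. R. S. Varadhan. {\em Multidimensional Diffusion Processes}. Springer, 1979.

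\bibitem[Tanaka et al.(1974)]{TTW74} H. Tanaka, M. Tsuchiya and S. Watanabe. Perturbation of drift-type for L\'evy processes. {\em J. Math. Kyoto Univ.} 14, 73--92, 1974.

\bibitem[Tsuchiya(1980)]{Tsu80} M. Tsuchiya. On the stochastic differential equation for a two-dimensional Brownian motion with boundary condition. {\em J. Math. Soc. Japan} 32(2), 1980.

\bibitem[Varadhan and Williams(1985)]{VW85} S. R. S. Varadhan and R. J. Williams. Brownian motion in a wedge with oblique reflection. {\em Comm. Pure Appl. Math.} 38, 405--443, 1985.

\bibitem[Zygmund(1959)]{Zyg59} A. Zygmund. {\em Trigonometric Series}, second edition. Cambridge University Press, 1959.

\end{thebibliography}

\end{document}
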